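\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}

\numberwithin{equation}{section}
\def\nt{\noindent}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}

\begin{document}

\title{Periodic orbits of expansive flows and homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that every expansive homeomorphism of a closed manifold has a periodic point, and that every nonsingular expansive flow on a closed manifold has a periodic orbit. Nothing is assumed about smoothness, genericity or dimension. More generally, an attracting set on which a vector field is rescaling expansive contains a singularity or a periodic orbit. The proof applies Smith theory to the involution that exchanges the two points of an asymptotic pair. With the same tool we prove that every expansive homeomorphism of a closed connected $3$-manifold without wandering points is conjugate to a linear Anosov automorphism of the $3$-torus.
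\end{abstract}

\maketitle

\section{Introduction}

Hyperbolic systems are expansive, and it is an old problem to decide how much of hyperbolicity can be recovered from expansiveness alone. Let $M$ be a closed topological manifold of dimension $n\ge 1$ with a metric $d$. A homeomorphism $f$ of $M$ is {\it expansive} on a compact invariant set $\Lambda$ if there is $c>0$ such that two points $x,y\in\Lambda$ with $d(f^k(x),f^k(y))\le c$ for all $k\in\Z$ must coincide. For flows we use the notion of Bowen-Walters \cite{BW}.

\begin{Definition}\label{expansive}
{\rm Let $\Lambda$ be a compact invariant set, without singularities, of a continuous flow $\varphi_t$. The flow is {\it expansive} on $\Lambda$ if to every $\epsilon>0$ there corresponds $c>0$ with the following property. Whenever $x,y\in\Lambda$ and an increasing homeomorphism $\theta$ of $\R$ fixing $0$ satisfy $d(\varphi_t(x),\varphi_{\theta(t)}(y))\le c$ for all $t$, one has $y\in\varphi_{[-\epsilon,\epsilon]}(x)$.}
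\end{Definition}

To handle a $C^1$ vector field $X$ with singularities, Wen-Wen \cite{WW} introduced {\it rescaling expansiveness}. There the bound $c$ is replaced by $c\|X(\varphi_t(x))\|$, the function $\theta$ is any increasing continuous function, and the conclusion is that $\varphi_{\theta(t)}(y)\in\varphi_{[-\epsilon,\epsilon]}(\varphi_t(x))$ for all $t$. They showed that multisingular hyperbolic sets have this property, and they proved the converse for isolated chain transitive sets of $C^1$ generic vector fields.

That converse is obtained by perturbing periodic orbits. For an individual expansive system, which one is not allowed to perturb, it has not been known in general whether there is a periodic orbit at all. The low dimensional cases are understood. Expansive homeomorphisms of surfaces are conjugate to Anosov or pseudo-Anosov maps, by Hiraide \cite{H} and Lewowicz \cite{L}. Nonsingular expansive flows on $3$-manifolds have stable and unstable foliations of the same kind, by Inaba-Matsumoto \cite{IM} and Paternain \cite{P}. In higher dimensions the closest general result we know is Ma\~n\'e's theorem \cite{Ma} that minimal sets of expansive homeomorphisms are zero dimensional. Expansiveness gives upper bounds for the number of periodic orbits, see \cite{BW} and, for singular flows, the recent papers \cite{Mo, PYYZ}. The lower bounds in \cite{PYYZ} assume multisingular hyperbolicity.

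We settle the existence problem in every dimension. Write $\varphi_t$ for a flow ($t\in\R$) or for the iterates of a homeomorphism ($t\in\Z$). A {\it trapping region} is a nonempty compact set $U$ with $\varphi_t(U)\subset\Int U$ for all $t>0$. Its {\it attracting set} is $\Lambda=\bigcap_{t\ge0}\varphi_t(U)$. The case $U=\Lambda=M$ is allowed.

\vskip 0.2cm

\nt {\bf Theorem A. } {\it Let $U$ be a trapping region of a homeomorphism or a continuous flow on a closed manifold. In the case of a flow, assume that $U$ contains no singularity. If the system is expansive on the attracting set $\Lambda$ of $U$, then $\Lambda$ contains a periodic orbit. Moreover, every family of pairwise disjoint trapping regions contained in $U$ is finite.

In particular, every expansive homeomorphism and every nonsingular expansive flow on a closed manifold has a periodic orbit.}

\vskip 0.2cm

So the conclusion of the Seifert conjecture, which fails for smooth flows on $S^3$ \cite{Ku}, holds for expansive flows on all closed manifolds. One cannot replace $\Lambda$ by an arbitrary compact invariant set, as an aperiodic subshift of a horseshoe shows. On a compact set without singularities $\|X\|$ has a positive lower bound, so rescaling expansiveness implies Definition \ref{expansive} there. This gives the following.

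\begin{Corollary}
If a $C^1$ vector field on a closed manifold is rescaling expansive on an attracting set $\Lambda$, then $\Lambda$ contains a singularity or a periodic orbit.
\end{Corollary}

Our second result recovers hyperbolicity in full, up to conjugacy. Vieitez proved that an expansive homeomorphism of a closed orientable $3$-manifold is conjugate to an Anosov automorphism in two cases: if its topologically hyperbolic periodic points are dense \cite{V1} (see also Artigue-Brum-Potrie \cite{ABP}), and if it is a $C^{1+\alpha}$ diffeomorphism without wandering points \cite{V2}. We show that neither periodic points nor smoothness have to be assumed.

\vskip 0.2cm

\nt {\bf Theorem B. } {\it Let $f$ be an expansive homeomorphism of a closed connected $3$-manifold $M$. If $f$ has no wandering points, then $M$ is the $3$-torus and $f$ is conjugate to a linear Anosov automorphism.}

\vskip 0.2cm

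This applies when $f$ is transitive, or preserves a probability measure of full support. The hypothesis on wandering points cannot be dropped, because of the quasi-Anosov diffeomorphism of Franks-Robinson \cite{FR}.

Here is the idea of the proofs. The space of forward asymptotic pairs $(x,y)$ carries the involution $(x,y)\mapsto(y,x)$, whose fixed set is the diagonal. By Smith theory this space has nonzero mod $2$ cohomology with compact supports. Hence so does the stable set of some point. We carry a nonzero class along the orbit of that point. At close returns the class lies in a finite group, so it repeats, and a repetition closes the orbit. In dimension three, duality shows in addition that some stable or unstable set locally separates $M$, and from this we build a local product structure.

Regarding the diagonal as an isolated invariant set is in the spirit of Lewowicz \cite{L}. The blocks of Section 4 are a version of Conley's index pairs \cite{C}, and we use them through Wa\.zewski's principle. Crossing a separating unstable set by stable continua is the method of \cite{H, L, V1, ABP}. The use of the involution is, to our knowledge, new.

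Two questions are not answered here. We do not prove that there are infinitely many periodic orbits when $U=M$ and $n\ge3$. Nor do we classify expansive homeomorphisms of $3$-manifolds that have wandering points.

\section{Synchronized pairs}

In Sections 2--4, $U$ and $\Lambda$ are as in Theorem A, and $U_1=\varphi_1(U)$. We need to synchronize nearby orbits in a way that treats the two orbits symmetrically.

Consider first a flow. Since $U$ is compact and contains no singularity, there is $a>0$ such that $\varphi_a$ fixes no point of $U$. Let $\Phi$ be an embedding of $M$ in a Euclidean space, and put
$$u=\int_0^a\Phi\circ\varphi_s\,ds,\qquad v=\Phi\circ\varphi_a-\Phi,\qquad w=\frac1{a'}\int_0^{a'}v\circ\varphi_s\,ds .$$
The maps $u$ and $w$ are continuously differentiable along the flow, and the derivative of $u$ is $v$. Fix $a'>0$ so small that $\langle v,w\rangle>0$ on $U$. Define
$$\tau(x,y)=\langle u(y)-u(x),\ w(x)+w(y)\rangle .$$
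Then $\tau(y,x)=-\tau(x,y)$. The derivatives $\partial_1\tau$ and $\partial_2\tau$ along the flow in the two variables are continuous. On the diagonal they equal $-2\langle v,w\rangle$ and $2\langle v,w\rangle$. So there is $c_0>0$ such that
$$\partial_2\tau>0,\qquad 1/2\le-\partial_1\tau/\partial_2\tau\le2$$
whenever $x,y\in U$ and $d(x,y)\le c_0$. Let
$$P=\{(x,y)\in\Int U\times\Int U:\ d(x,y)<c_0,\ \tau(x,y)=0\}.$$
By the implicit function theorem $P$ carries a continuous local flow
$$\psi_t(x,y)=(\varphi_t(x),\varphi_{\theta(t)}(y)),\qquad \theta(0)=0,\quad 1/2\le\theta'\le2 .$$
The involution $\iota(x,y)=(y,x)$ preserves $P$ and sends oriented orbits of $\psi$ to oriented orbits. Fix $\epsilon_0\in(0,1)$ such that $\tau(x,\varphi_s(x))\ne0$ for $x\in\Lambda$ and $0<|s|\le\epsilon_0$.

For a homeomorphism $f$ we simply take $P=\Int U\times\Int U$, $\psi_t=f^t\times f^t$ and $c_0=\infty$.

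In both cases let
$$N_x=\{y:(x,y)\in P\}.$$
For a flow, $N_x$ is a local cross section, because $\tau(x,\cdot)$ increases strictly along orbits. Thus in both cases $N_x$ is locally a retract of an open subset of $M$, and so it is a Euclidean neighborhood retract (ENR).

Fix $c\in(0,c_0)$ so small that the closed $c$-neighborhood of $U_1$ lies in $\Int U$, and that $2c$ is a constant of expansiveness on $\Lambda$ (for a flow, one that corresponds to $\epsilon_0$). The set
$$P_c=\{(x,y)\in P:\ x\in U_1,\ d(x,y)\le c\}$$
is compact. For $p=(x,y)$ we write $d(p)=d(x,y)$.

\begin{Lemma}\label{uniform}
For every $\eta>0$ there is $T>0$ such that, if $\psi_t(p)\in P_c$ for all $|t|\le T$, then $d(p)<\eta$.
\end{Lemma}

\begin{proof}
Otherwise compactness gives $(x,y)$ with $d(x,y)\ge\eta$ whose whole orbit lies in $P_c$. The full orbits of $x$ and $y$ lie in $U$, so $x,y\in\Lambda$. For a homeomorphism this contradicts expansiveness. For a flow we get $y=\varphi_s(x)$ with $|s|\le\epsilon_0$. Then $\tau(x,y)=0$ forces $s=0$, again a contradiction.
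\end{proof}

Put $\delta=c/4$, and fix an integer $T\ge2$ that works for $\eta=\delta/2$. For $p=(x,y)\in P$ with $x\in U_1$, let
$$\ell(p)=\max_{0\le t\le T}d(\psi_t(p))$$
if the distance stays below $c$ up to time $T$, and let $\ell(p)=c$ otherwise. The function $\ell$ is continuous, and $G=\psi_T$ is defined on $\{\ell<c\}$. Write $\ell_j=\ell\circ G^j$. This is defined where $\ell_0,\dots,\ell_{j-1}<c$. The choice of $T$ gives
\begin{equation}\label{peak}
\ell_0,\ \ell_1,\ \ell_2<c\quad\Longrightarrow\quad\ell_1<\delta/2 .
\end{equation}

For $x\in U_1$ write $x_j=\varphi_{jT}(x)$. When $x$ is understood, we regard the $\ell_j$ as functions on $N_x$, and $G$ as an open embedding of $\{\ell_0<c\}\subset N_x$ into $N_{x_1}$. The local stable set
$$S(x)=\{y\in N_x:\ \ell_j(y)<\delta\ \text{ for all } j\ge0\}$$
is locally compact, since by (\ref{peak}) the inequalities with $j\ge1$ may be replaced by $\ell_j\le\delta$. The map $G$ sends it onto an open subset of $S(x_1)$.

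Finally we compare nearby sections. Let $z\in\Lambda$, and let $x\in U_1$ be close to $z$. Sliding for a short time along the flow defines an embedding
$$h_x:\{y\in N_z:\ d(z,y)\le c\}\to N_x .$$
It sends $\{d(z,\cdot)<c\}$ onto an open subset of $N_x$ that contains $\{d(x,\cdot)\le c/2\}$. The sliding times tend uniformly to $0$ as $x\to z$. All this follows from $\partial_2\tau>0$. For a homeomorphism, $h_x$ is the inclusion.

\section{Cohomology of stable sets}

Coefficients are in the field $\F$ with two elements. We write $H^*_c$ for sheaf cohomology with compact supports, on locally compact Hausdorff spaces. For a compact pair $(K,L)$, the group $H_c^*(K\setminus L)$ is the \v Cech cohomology $\check H^*(K,L)$.

By a {\it passage} $g:A\Rightarrow A'$ we mean a homeomorphism from a closed subset of $A$ onto an open subset of $A'$. Restriction followed by extension by zero gives a map
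$$g_*:H^*_c(A)\to H^*_c(A').$$
Extend $g^{-1}$ by sending all other points to infinity. This is a continuous map between the one-point compactifications, and it induces $g_*$. Hence passages compose as partially defined maps, and $(g'\circ g)_*=g'_*\circ g_*$. Note that if $g_*\neq0$, then the domain of $g$ is nonempty.

We use three standard facts, see \cite{Br} and \cite[Chapter VIII]{D}.

\vskip 0.1cm
(H1) {\it Continuity.} The cohomology $H_c^*$ of a decreasing intersection of closed subsets, or of an increasing union of open subsets, is the direct limit of their cohomologies. A class that vanishes on a compact pair in $M$ vanishes on a neighborhood of the pair.

(H2) {\it Fibers.} If $\pi:R\to Y$ is continuous and $H^*_c(\pi^{-1}(y))=0$ for all $y$, then $H^*_c(R)=0$. This follows from the Leray spectral sequence with compact supports.

(H3) {\it Duality.} For $O$ open in $M$ and $K$ closed in $M$ there is an isomorphism $H^k_c(O\cap K)\cong H_{n-k}(O,O\setminus K)$. It is natural with respect to enlarging $O$ and shrinking $K$.
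\vskip 0.1cm

The next two lemmas are classical as well. The first is due to P. A. Smith. We include the short proofs.

\begin{Lemma}\label{smith}
Let $\iota$ be an involution of a locally compact Hausdorff space $R$ that locally embeds in $M\times M$, and let $\Delta$ be its fixed set. If $H_c^*(R)=0$, then $H_c^*(\Delta)=0$.
\end{Lemma}

\begin{proof}
Let $q:R\to R/\iota$ be the projection and $R'=q(R\setminus\Delta)$. On $R/\iota$ there is an exact sequence of sheaves
$$0\to\F_{R'}\to q_*\F\to\F_{R'}\oplus\F_\Delta\to0,$$
where $\F_{R'}$ and $\F_\Delta$ are extended by zero. The first map is pull-back. The second consists of the sum over the two preimages and the restriction to $\Delta$. If $H_c^*(R)=0$, then
$$H^k_c(R')\oplus H^k_c(\Delta)\cong H^{k+1}_c(R')$$
for all $k$. The right side vanishes for $k\ge2n$. Descending induction on $k$ shows that all these groups vanish.
\end{proof}

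\begin{Lemma}\label{finite}
Let $O,O'$ be open subsets and $K,K'$ compact subsets of an ENR, with $\overline O\subset O'$ and $K'\subset\Int K$. Then the identity of $O\cap K'$ is a passage $O\cap K\Rightarrow O'\cap K'$, and the induced map has finite image.
\end{Lemma}

\begin{proof}
The first assertion is clear. The map is induced by the inclusion of $(K',K'\setminus O')$ in $(K,K\setminus O)$. Embed the ENR in a Euclidean space, and let $r$ be a retraction of a neighborhood onto it. The second pair is a neighborhood of the first in the ENR. Hence there is a pair of finite polyhedra that contains the first pair and is mapped by $r$ into the second. So the map factors through a finite dimensional vector space over $\F$.
\end{proof}

The following proposition is the source of both theorems.

\begin{Proposition}\label{class}
Let $U'\subset U$ be a trapping region. There are $x\in\varphi_1(U')$, an integer $k$ and a class $\alpha\in H^k_c(S(x))$ such that $G^j_*\alpha\ne0$ in $H_c^k(S(x_j))$ for all $j\ge0$.
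\end{Proposition}

\begin{proof}
Let $Y=\bigcup_{t\ge0}\varphi_{-t}(U')$ be the basin of $U'$. It is open and invariant. Put
$$R_0=\{p=(x,y)\in P:\ x\in Y,\ d(\psi_t(p))<\delta\ \text{ for all } t\ge0\}.$$
By Lemma \ref{uniform}, for $t\ge T+1$ the strict inequality can be replaced by the weak one. So $R_0$ is locally closed in $P$, and hence locally compact. By the same lemma $d(\psi_t(p))\to0$ for $p\in R_0$, which implies $y\in Y$. Therefore $\iota(R_0)=R_0$.

The map $\psi_T$ is an open embedding of $R_0$ into itself. Let $R$ be the direct limit of
$$R_0\xrightarrow{\ \psi_T\ }R_0\xrightarrow{\ \psi_T\ }R_0\longrightarrow\cdots .$$
It is a locally compact Hausdorff space, an increasing union of open copies of $R_0$.

\vskip 0.2cm
\nt{\bf Claim.} $H^*_c(R)\ne0$.
\vskip 0.2cm

For a homeomorphism, $\iota$ commutes with $\psi_T$. It therefore acts on $R$, with fixed set homeomorphic to $Y$. A nonempty open subset of $M$ has $H^n_c\neq0$, so Lemma \ref{smith} applies.

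For a flow, apply Lemma \ref{smith} to $R_0$, where the fixed set is $Y\cap\Int U$. We get $H_c^*(R_0)\ne0$. The map $(p,t)\mapsto(\psi_t(p),t)$ is an open embedding of $R_0\times[0,T]$ into itself, and the map it induces on $H_c^*$ commutes with restriction to the slices $t=0$ and $t=T$. By homotopy invariance, these two restrictions are the same isomorphism onto $H_c^*(R_0)$. Hence $(\psi_T)_*$ is the identity, and $H_c^*(R)\cong H_c^*(R_0)$ by (H1). The claim follows.

\vskip 0.2cm
Define $\pi:R\to Y$ on the $j$-th copy of $R_0$ by $\pi(x,y)=\varphi_{-jT}(x)$. By (H2) some fiber $\pi^{-1}(x)$ has nonzero $H^k_c$ for some $k$. This fiber is the direct limit of the open embeddings $G:S(x_j)\to S(x_{j+1})$, for large $j$. By (H1) a nonzero class comes from some $S(x_j)$, and we may take $j$ so large that $x_j\in\varphi_1(U')$. Replace $x$ by $x_j$.
\end{proof}

\section{Proof of Theorem A}

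The sets $S(x)$ need not vary continuously with $x$, and their cohomology may be infinite. So we transfer the class $\alpha$ to sets that depend only on a finite piece of orbit.

\begin{Definition}
{\rm A {\it block} at $x\in U_1$ is a set $A=O\cap K$, where $O\subset N_x$ is open, $K\subset N_x$ is compact, and
$$\{\ell_0<\delta/2\}\subset O\subset\{\ell_0<c\},\qquad O\cap\{\ell_1<\delta/2\}\subset K\subset\{\ell_0<c,\ \ell_1<c\}.$$}
\end{Definition}

\begin{Lemma}\label{blocks}
If $A=O\cap K$ is a block at $x$ and $A'=O'\cap K'$ is a block at $x_1$, then the restriction of $G$ to $A\cap G^{-1}(A')$ is a passage $A\Rightarrow A'$.
\end{Lemma}

\begin{proof}
Suppose $y\in O$ and $G(y)\in K'$. Then $\ell_1(y)<\delta/2$ by (\ref{peak}), so $y\in K$ and $G(y)\in O'$. Thus the domain equals $A\cap G^{-1}(K')$, which is closed in $A$. The image equals $A'\cap G(O)$, which is open in $A'$.
\end{proof}

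Let $x$ and $\alpha$ be given by Proposition \ref{class}. Consider the blocks
$$A_m=\{\ell_0<\delta\}\cap\{\ell_0\le\delta,\ \ell_1\le\delta\}\subset N_{x_m},\qquad m\ge0 .$$
Let $F_b$ be the domain of the composite passage $A_0\Rightarrow\cdots\Rightarrow A_b$. The sets $F_b$ are closed in $A_0$ and decrease to $S(x)$. By (H1), $\alpha$ extends to a class on some $F_b$. Push this class forward by the open embedding $G^b:F_b\to A_b$, and then by the subsequent passages. We obtain classes
$$\alpha_m\in H^k_c(A_m),\qquad \alpha_{m+1}=G_*\alpha_m,\qquad m\ge b .$$
The restriction of $\alpha_m$ to the closed subset $S(x_m)$ is $G^m_*\alpha$. Hence $\alpha_m\ne0$ for all $m\ge b$.

For $z\in\Lambda$ define subsets of $N_z$ by
\begin{equation}\label{reference}
\begin{aligned}
O&=\{\ell_0<\delta\},&\quad K&=\{\ell_0\le3\delta,\ \ell_1\le2\delta\},&\quad B&=O\cap K,\\
O'&=\{\ell_0<2\delta\},&K'&=\{\ell_0\le2\delta,\ \ell_1\le\delta\},&B'&=O'\cap K'.
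\end{aligned}
\end{equation}
By Lemma \ref{finite}, the passage $B\Rightarrow B'$ has a finite image $I_z\subset H_c^*(B')$.

Choose a neighborhood $V_z$ of $z$ in $U_1$ so small that, for $x'\in V_z$, the map $h_{x'}$ changes $\ell_0$ by less than $\delta/2$ on its domain, and changes $\ell_1$ by less than $\delta/2$ on $\{\ell_0\le3\delta\}$. Then $h_{x'}(B)$ and $h_{x'}(B')$ are blocks at $x'$. For a flow, fix $s_0\in(0,1/8)$ such that $d(\varphi_s(y),y)<\delta/2$ for all $y$ and $|s|\le s_0$. We also require that the sliding times be smaller than $s_0$ in absolute value.

Suppose $m>b$ and $x_m\in V_z$. Identify $B$ and $B'$ with their images under $h_{x_m}$. Lemma \ref{blocks} gives passages
\begin{equation}\label{detour}
A_{m-1}\Rightarrow B\Rightarrow B'\Rightarrow A_{m+1}.
\end{equation}
Their composite equals $A_{m-1}\Rightarrow A_m\Rightarrow A_{m+1}$. Indeed, if $y\in A_{m-1}$ and $G^2(y)\in A_{m+1}$, then $\ell_0$ and $\ell_1$ are less than $\delta/2$ at $G(y)$ by (\ref{peak}), so $G(y)$ lies in every block at $x_m$. Let
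$$\beta_m\in I_z$$
be the image of $\alpha_{m-1}$ in $H^k_c(B')$. The last passage in (\ref{detour}) sends $\beta_m$ to $\alpha_{m+1}$. In particular $\beta_m\neq0$.

\bigskip
\nt{\bf Proof of Theorem A.} Take $U'=U$, and let $z\in\Lambda$ be an accumulation point of the sequence $x_m$. Since $I_z$ is finite, there are $m>b$ and $m'\ge m+2$ with $x_m,x_{m'}\in V_z$ and $\beta_m=\beta_{m'}$. Consider the loop
$$\Theta:\ B'\Rightarrow A_{m+1}\Rightarrow\cdots\Rightarrow A_{m'-1}\Rightarrow B\Rightarrow B',$$
which leaves through (\ref{detour}) at time $m$ and returns through (\ref{detour}) at time $m'$. We have $\Theta_*\beta_m=\beta_m\ne0$. So every iterate of $\Theta$ has a nonempty domain.

The map $\Theta$ is a restriction of $h_{x_{m'}}^{-1}\circ G^{m'-m}\circ h_{x_m}$, and it extends continuously by this formula to the compact closure of its domain. By compactness there is a sequence $(y_i)_{i\in\Z}$ in this closure with $y_{i+1}=\Theta(y_i)$. All the $y_i$ lie on one orbit.

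The synchronized orbit of $h_{x_m}(y_i)$ stays within $3\delta$ of the segment $\varphi_{[mT,m'T]}(x)$. For a flow, correct its reparametrization by an affine function of size at most $s_0$, so that it runs exactly from $y_i$ to $y_{i+1}$. The reparametrization is still increasing, and the distance is still less than $c$. Thus the full orbit of $y_0$ lies in $U$, and hence in $\Lambda$.

Matching the arc from $y_i$ to $y_{i+1}$ with the arc from $y_{i+1}$ to $y_{i+2}$, we see that the orbits of $y_0$ and $y_1$ stay $2c$-close for all time. For a homeomorphism this gives $y_0=y_1=f^{(m'-m)T}(y_0)$. For a flow it gives $y_1=\varphi_s(y_0)$ with $|s|\le\epsilon_0<1$. On the other hand $y_1=\varphi_t(y_0)$ with
$$t\ge(m'-m)T/2-2s_0>1.$$
In both cases $y_0$ is periodic.

Now suppose $U$ contains pairwise disjoint trapping regions $U^1,U^2,\dots$. Proposition \ref{class} gives points $x^i\in\varphi_1(U^i)$, with nonzero classes $\alpha^i_m$ on blocks $A^i_m$ for $m\ge b_i$. Let $z^i$ be an accumulation point of $(x^i_m)_{m}$. Passing to a subsequence, we may assume that $z^i\to z\in\Lambda$ and that every $z^i$ lies in the interior of $V_z$. For each $i$ choose $\beta^i\in I_z$ that occurs as $\beta^i_m$ for infinitely many $m$. There are $i\ne j$ with $\beta^i=\beta^j$.

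For suitable arbitrarily large $m$ and $m'$, and for any $l\ge1$, the composite
$$A^i_{b_i}\Rightarrow\cdots\Rightarrow A^i_{m-1}\Rightarrow B\Rightarrow B'\Rightarrow A^j_{m'+1}\Rightarrow\cdots\Rightarrow A^j_{m'+l}$$
sends $\alpha^i_{b_i}$ to $\alpha^j_{m'+l}\ne0$. So there is an orbit that follows the orbit of $x^i$ for an arbitrarily long time, and afterwards follows that of $x^j$ for an arbitrarily long time. By Lemma \ref{uniform}, in the middle of the first stretch it is as close as we like to the compact set $\varphi_1(U^i)\subset\Int U^i$. Thus it enters $U^i$, and likewise it later enters $U^j$. This is impossible, because it cannot leave $U^i$. Theorem A is proved. \qed

\vskip 0.2cm
\nt{\bf Remark.} When $U=M$, the existence of a periodic orbit holds for every nonempty compact ENR $M$, for instance a finite polyhedron. In Proposition \ref{class} one uses $H^0(M)\neq0$ in place of $H^n_c(Y)\ne0$.

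\section{Separating unstable sets}

From now on $f$ is an expansive homeomorphism of a closed connected manifold $M$. By Fathi \cite[Theorem 5.1]{F} we may choose the metric $d$ and constants $e>0$, $\lambda>1$ so that
\begin{equation}\label{fathi}
\max\{d(f(x),f(y)),\ d(f^{-1}(x),f^{-1}(y))\}\ge\lambda\, d(x,y)\quad\text{ if } d(x,y)\le e .
\end{equation}
We write $B(y,r)$ and $\overline B(y,r)$ for open and closed balls. Put
$$W^u_N(y)=\{z:\ d(f^{-j}(z),f^{-j}(y))\le e\ \text{ for } 0\le j\le N\},\qquad W^u(y)=\bigcap_NW^u_N(y).$$
Define $W^s(y)$ in the same way with $f^{-1}$ in place of $f$. These are the {\it local} unstable and stable sets. By (\ref{fathi}),
$$d(f^{-j}(z),f^{-j}(y))\le\lambda^{-j}d(z,y)\quad\text{ for } z\in W^u(y),\ j\ge0,$$
and similarly for $W^s$. Hence, on a set of diameter at most $e/2$, the relations $z\in W^u(y)$ and $z\in W^s(y)$ are closed equivalence relations. A class of the first meets a class of the second in at most one point.

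We will use two further facts. The first is due to Hiraide \cite[Proposition C]{H} and Lewowicz \cite{L}.

\vskip 0.2cm
\nt{\bf Fact 1.} {\it For every $\epsilon\in(0,e]$ there is $\rho(\epsilon)\in(0,\epsilon]$ such that every $z\in M$ lies in a continuum $C_z\subset W^s(z)\cap\overline B(z,\epsilon)$ that contains a point at distance at least $\rho(\epsilon)$ from $z$. The same holds for $W^u$.}
\vskip 0.2cm

In particular $W^u(y)\cap B(y,e/4)$ is nowhere dense.

\vskip 0.2cm
\nt{\bf Fact 2.} {\it For every $\rho>0$ there are $N$ and $\eta>0$ with the following property. Let $z,z'\in\overline B(y,e/4)$ and $z'\in W^s(z)$. If both points lie in $W^u_N(y)$, or both lie within $\eta$ of $W^u(y)$, then $d(z,z')<\rho$.}
\vskip 0.2cm

Indeed, otherwise a limit would give two distinct points in the same stable class and the same unstable class.

Fact 1 only says that stable and unstable sets have dimension at least one. The next proposition finds a stable set and an unstable set whose dimensions add up to at least $n$.

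\begin{Proposition}\label{dual}
There are $x,z\in M$, an integer $k$, and locally compact sets $Z^s\subset W^s(x)\cap B(x,e/4)$ and $Z^u\subset W^u(z)\cap B(z,e/4)$ such that $H^k_c(Z^s)\ne0$ and $H^{n-k}_c(Z^u)\ne0$.
\end{Proposition}

\begin{proof}
Apply the previous sections with $U=U'=M$ and $c\le e/4$. Take $Z^s=S(x)$, where $x$ is given by Proposition \ref{class}. Choose $z$ and an infinite set of times $m$ along which $x_m\to z$ and $\beta_m$ equals a fixed class $\beta\ne0$. We use the sets (\ref{reference}).

Let $O_m$ be the open set of points $y\in O$ such that $d(f^{-j}(y),f^{-j}(x_m))<c$ for $0\le j\le(m-b)T$. The image of the passage $A_b\Rightarrow\cdots\Rightarrow A_{m-1}\Rightarrow B$ lies in $O_m\cap K$. So $\beta$ comes from $H^k_c(O_m\cap K)$. By (H3), we may view $\beta$ as a nonzero element of $H_{n-k}(O',O'\setminus K')$ that comes from $H_{n-k}(O_m,O_m\setminus K)$ for each of our $m$. Choose $\gamma\in H^{n-k}(O',O'\setminus K')$ with $\langle\gamma,\beta\rangle\ne0$.

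Put $Q=W^u(z)\cap\overline O$ and $Q'=Q\setminus\Int K$. This compact pair lies in $(O',O'\setminus K')$. As $m\to\infty$, the sets $O_m$ accumulate only on $Q$, and the sets $O_m\setminus K$ only on $Q'$. If $\gamma$ vanished on $(Q,Q')$, then by (H1) it would vanish on $(O_m,O_m\setminus K)$ for large $m$. This contradicts $\langle\gamma,\beta\rangle\ne0$. Hence $\check H^{n-k}(Q,Q')\ne0$, and we take $Z^u=Q\setminus Q'$.
\end{proof}

Next we study the complement of an unstable set. First we show that its components cannot be thin.

\begin{Lemma}\label{thin}
For every $\epsilon\in(0,e/4]$ there are $N$ and $\rho>0$ such that, for every $y\in M$, no component of $B(y,\epsilon)\setminus W^u(y)$ that meets $B(y,\rho)$ is contained in $W^u_N(y)$.
\end{Lemma}

\begin{proof}
By compactness and Brouwer degree, there is $\rho\in(0,\rho(\epsilon/4))$, independent of $y$, such that every continuous map $g:B(y,\epsilon/2)\to M$ that moves points by less than $\rho$ has $B(y,\rho)$ in its image. Let $N$ be given by Fact 2 for this $\rho$.

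Suppose a component $D\subset W_N^u(y)$ meets $B(y,\rho)$. Let $z\in D\cap B(y,\epsilon/2)$, and take the continuum $C_z$ of Fact 1 for $\epsilon/4$. By Fact 2 it is not contained in $D$. So it meets $W^u(y)$. Thus $W^s(z)\cap W^u(y)\cap\overline B(y,\epsilon)$ consists of exactly one point $g(z)$, and $d(z,g(z))<\rho$ by Fact 2.

For $z\in\partial D\cap B(y,\epsilon/2)$ the same intersection is $\{z\}$. So $g$ is defined on $\overline D\cap B(y,\epsilon/2)$. It has a closed graph, and hence is continuous. Extend $g$ by the identity outside $D$. We get a continuous map on $B(y,\epsilon/2)$ that moves points by less than $\rho$ and whose image misses $D$. This contradicts the choice of $\rho$.
\end{proof}

\begin{Lemma}\label{sides}
Let $V$ be open, $0<r\le e/4$ and $\overline B(y,r)\subset V$.

$(1)$ Let $D$ be a union of components of $V\setminus W^u(y)$ with $y\in\overline D$. Then there is a continuum $C\subset W^s(y)\cap\overline B(y,r)$ that joins $y$ to a point at distance $r$ from $y$ and satisfies $C\setminus\{y\}\subset D$.

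$(2)$ Some neighborhood of $y$ meets only finitely many components of $V\setminus W^u(y)$.
\end{Lemma}

\begin{proof}
(1) Take $N$ and $\rho$ from Lemma \ref{thin} for $\epsilon=r/2$. Write $y_j=f^j(y)$. Given $k\ge N$, choose $z\in D$ such that
$$d(f^j(z),y_j)<\min\{\rho,\ r/2,\ 1/k\}\quad\text{ for } 0\le j\le k.$$
Then $f^k(z)\notin W^u(y_k)$. By Lemma \ref{thin}, there is a path in $B(y_k,r/2)\setminus W^u(y_k)$ from $f^k(z)$ to a point outside $W^u_N(y_k)$. Apply $f^{-k}$ to this path, and stop it at the first point $w$ where
$$\max_{0\le j\le k}d(f^j(w),y_j)=r .$$
Call the result $\gamma_k$. The maximum is not attained at $j=k$, and by (\ref{fathi}) it is not attained at any $0<j<k$. So $d(w,y)=r$.

The path $\gamma_k$ misses $W^u(y)$, since $f^k$ would send a point of intersection into $W^u(y_k)$. It starts in $D$ and lies in $V$, so $\gamma_k\subset D$. Let $C$ be a Hausdorff limit of a subsequence of the $\gamma_k$. Then $C$ is a continuum in $\overline D\cap W^s(y)\cap\overline B(y,r)$ that joins $y$ to a point at distance $r$. Since $C\cap W^u(y)=\{y\}$, the rest of $C$ lies in $D$.

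(2) Let $\eta$ be given by Fact 2 for $\rho=r$. The points of $\overline B(y,r)$ at distance at least $\eta$ from $W^u(y)$ form a compact set, which meets only finitely many components. Let $D$ be the union of the other components. If $y\in\overline D$, the two ends of the continuum given by (1) contradict Fact 2.
\end{proof}

\begin{Definition}
{\rm A point $y$ is {\it two-sided in} an open neighborhood $V$ of $y$ if it lies in the closures of two different components of $V\setminus W^u(y)$. It is {\it two-sided} if this holds for some $V$.}
\end{Definition}

By Lemma \ref{sides}(2), it suffices that every neighborhood of $y$ meet at least two components.

\begin{Proposition}\label{exists}
If $n=3$, then $f$ or $f^{-1}$ has a two-sided point.
\end{Proposition}

\begin{proof}
In Proposition \ref{dual} one of the numbers $k$, $3-k$ is at least $2$. Replacing $f$ by $f^{-1}$ if necessary, we get a locally compact set $Z\subset W^u(z)\cap B(z,e/4)$ with $H^q_c(Z)\ne0$ for some $q\in\{2,3\}$. Choose an open set $V\subset B(z,e/4)$ in which $Z$ is closed. By (H3), $H_{3-q}(V,V\setminus Z)\ne0$. Since $Z$ is nowhere dense, $q=2$.

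Suppose $Z$ disconnects no open subset of $V$ homeomorphic to $\R^3$. After a fine subdivision, every loop in $V$, and every path with ends outside $Z$, could then be deformed off $Z$. This would give $H_1(V,V\setminus Z)=0$. So $Z$ disconnects some connected open set $V'\subset V$. The larger nowhere dense set $W^u(z)\cap V'$ disconnects it too.

Since $V'$ is connected, there is $y\in V'$ all of whose neighborhoods meet at least two components of $V'\setminus W^u(z)$. Necessarily $y\in W^u(z)$, so $W^u(y)\cap V'=W^u(z)\cap V'$. Thus $y$ is two-sided in $V'$.
\end{proof}

Fix a finite cover $\mathcal E$ of $M$ by open sets homeomorphic to $\R^n$, each of diameter less than $e/4$. Fix $r\in(0,e/16)$ such that every ball $\overline B(y,4r)$ lies in a member of $\mathcal E$. Call $y$ {\it uniformly two-sided} if it is two-sided in some $E\in\mathcal E$ that contains $\overline B(y,4r)$.

\begin{Lemma}\label{grow}
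If $y$ is two-sided, then $y_k=f^k(y)$ is uniformly two-sided for all large $k$.
\end{Lemma}

\begin{proof}
There are an open set $V\ni y$ and a locally constant function $\chi:V\setminus W^u(y)\to\F$ that takes both values arbitrarily near $y$. Let $k$ be so large that $f^{-k}(W^u(y_k))\subset V$. Choose $E\in\mathcal E$ containing $\overline B(y_k,4r)$, and put
$$E'=\{z\in E\cap f^k(V):\ d(f^{-j}(z),y_{k-j})<e\ \text{ for } 0\le j\le k\}.$$
This is an open neighborhood of $E\cap W^u(y_k)$. A point $z\in E'$ lies in $W^u(y_k)$ if and only if $f^{-k}(z)\in W^u(y)$. So $\chi\circ f^{-k}$ is defined and locally constant on $E'\setminus W^u(y_k)$.

Apply the Mayer-Vietoris sequence to $E=E'\cup(E\setminus W^u(y_k))$. Since $H^1(E)=0$, we can write $\chi\circ f^{-k}=\chi_1+\chi_2$, where $\chi_1$ is locally constant on $E\setminus W^u(y_k)$ and $\chi_2$ is locally constant on $E'$. As $\chi_2$ is constant near $y_k$, the function $\chi_1$ takes both values arbitrarily near $y_k$.
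\end{proof}

\begin{Lemma}\label{wall}
Let $y$ be two-sided in $E\in\mathcal E$. There is a partition $E=D_y^+\sqcup\Sigma_y\sqcup D_y^-$ such that the sets $D^\pm_y$ are open, $\Sigma_y$ is the boundary in $E$ of each of them, and $\Sigma_y$ is a connected subset of $W^u(y)$ that contains $y$. Every point of $\Sigma_y$ is two-sided.
\end{Lemma}

\begin{proof}
Closures and boundaries are taken in $E$. Let $D_0,D_1$ be two components of $E\setminus W^u(y)$ whose closures contain $y$. Let $D_y^+$ be the component of $E\setminus\overline{D_0}$ that contains $D_1$. Put $\Sigma_y=\partial D_y^+$ and $D_y^-=E\setminus\overline{D^+_y}$. Then $y\in\Sigma_y\subset\partial D_0\subset W^u(y)$. Since $D_0\subset D_y^-$, we also have $\partial D_y^-=\Sigma_y$.

The set $E\setminus D^+_y$ is connected, being the union of $\overline{D_0}$ and some components of its complement. Thus $E$ is the union of the two closed connected sets $\overline{D_y^+}$ and $E\setminus D_y^+$. Their intersection $\Sigma_y$ is connected, because $\R^n$ is unicoherent.

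Finally, each point of $\Sigma_y$ is accumulated by $D_0$ and by $D_y^+\setminus W^u(y)$. So it is two-sided.
\end{proof}

\section{Proof of Theorem B}

A periodic point is {\it topologically hyperbolic} if an iterate of $f$ that fixes it is conjugate, near the point, to a hyperbolic linear map. We will verify the hypothesis of the following result of Vieitez and Artigue-Brum-Potrie.

\begin{Proposition}[\cite{V1, ABP}]\label{vieitez}
Let $f$ be an expansive homeomorphism of a closed connected $3$-manifold $M$. If the topologically hyperbolic periodic points of $f$ are dense, then $M$ is the $3$-torus and $f$ is conjugate to a linear Anosov automorphism.
\end{Proposition}

\nt{\bf Proof of Theorem B.} By Proposition \ref{exists} we may assume that $f$ has a two-sided point. Let $\eta<r$ be given by Fact 2 for the number $\rho(r)$ of Fact 1. Fix a finite cover of $M$ by connected open sets of diameter less than $\eta$, which we call {\it cells}.

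For each uniformly two-sided point $y$, choose a set $E\in\mathcal E$ as in the definition, a partition of $E$ as in Lemma \ref{wall}, and a cell containing $y$. The {\it type} of $y$ consists of $E$, the chosen cell, the list of cells contained in $D_y^+$, and the list of cells contained in $D_y^-$. There are finitely many types.

Let $y,y'$ have the same type, and let $z\in B(y,3r)$. If $z$ is at distance at least $\eta$ from $W^u(y)$, a cell containing $z$ lies in $D_y^+$ or in $D_y^-$. Hence
\begin{equation}\label{agree}
d(z,W^u(y))\ge\eta\quad\Longrightarrow\quad z\in(D_y^+\cap D_{y'}^+)\cup(D_y^-\cap D_{y'}^-).
\end{equation}

\vskip 0.2cm
\nt{\bf Claim 1.} {\it Let $y,y'$ have the same type. Then $W^s(y)\cap W^u(y')\cap\overline B(y,r)\ne\emptyset$. Moreover, if $y'\notin W^u(y)$ and $y\in D^\pm_{y'}$, then $y'\in D_y^\mp$.}
\vskip 0.2cm

Apply Lemma \ref{sides} to the sets $D_y^\pm\setminus W^u(y)$. We get continua $C^\pm\subset W^s(y)\cap\overline B(y,r)$, with $C^\pm\setminus\{y\}\subset D_y^\pm$, that join $y$ to points $z^\pm$ at distance $r$. By Fact 2 and (\ref{agree}), $z^\pm\in D^\pm_{y'}$. So $C^+\cup C^-$ meets $\Sigma_{y'}$. This is the first assertion.

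For the second, say $y\in D_{y'}^+$. Then $C^-$ meets $\Sigma_{y'}$ at a point of $D_y^-$. Since $\Sigma_{y'}$ is connected and disjoint from $\Sigma_y$, it lies in $D_y^-$. The other sign is treated in the same way, and Claim 1 is proved.

\vskip 0.2cm
Let $\Gamma$ be the closure of the union of the $\omega$-limit sets of all two-sided points. It is compact and invariant. For each type, take the closure of the set of points of that type. Denote these closed sets by $\Pi_1,\dots,\Pi_l$. By Lemma \ref{grow},
$$\Gamma\subset\Pi_1\cup\dots\cup\Pi_l .$$

\vskip 0.2cm
\nt{\bf Claim 2.} {\it If $y,y'$ have the same type, then $B(y,r)\cap D_y^-\cap D_{y'}^+\subset\Gamma$.}
\vskip 0.2cm

Let $z$ lie in this open set, and let $C_z$ be given by Fact 1 for $\epsilon=r$. If $C_z$ missed $\Sigma_y\cup\Sigma_{y'}$, it would lie in $D_y^-\cap D_{y'}^+$. By (\ref{agree}) it would then lie within $\eta$ of $W^u(y)$, contrary to Fact 2. So $W^s(z)$ contains a two-sided point, and $\omega(z)\subset\Gamma$. As $f$ has no wandering points, the points with $z\in\omega(z)$ are dense. Claim 2 follows.

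\vskip 0.2cm
\nt{\bf Claim 3.} {\it Every infinite compact invariant set $\Gamma'\subset\Gamma$ meets $\Int\Gamma$.}
\vskip 0.2cm

Suppose $\Gamma'$ were covered by $m$ local unstable sets. Then $\Gamma'=f^{-k}(\Gamma')$ would be covered by $m$ sets of arbitrarily small diameter, and would be finite. So some $\Pi_i$ contains three points $a_1,a_2,a_3$ of $\Gamma'$ in three different unstable classes.

The unstable relation is closed. Hence there are connected neighborhoods $V_j$ of $a_j$, whose union has diameter less than $r$, such that $W^u(y)\cap V_{j'}=\emptyset$ whenever $y\in V_j$ and $j'\ne j$. Choose points $y_j\in V_j$ of the type that defines $\Pi_i$.

Write $j\succ j'$ if $y_j\in D^+_{y_{j'}}$. By Claim 1, for $j\neq j'$ exactly one of $j\succ j'$ and $j'\succ j$ holds. So after renumbering we have $1\succ2$ and $2\succ3$. That is, $y_2\in D^-_{y_1}\cap D^+_{y_3}$. The connected set $V_2$ misses $\Sigma_{y_1}$ and $\Sigma_{y_3}$. Therefore
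$$V_2\subset B(y_1,r)\cap D^-_{y_1}\cap D^+_{y_3}\subset\Gamma$$
by Claim 2. Thus $a_2\in\Int\Gamma$, as required.

\vskip 0.2cm
\nt{\bf Claim 4.} $\Gamma=M$.
\vskip 0.2cm

First we check that $\Gamma$ is infinite. Take a set $\Sigma_y$ as in Lemma \ref{wall}. It separates a copy of $\R^3$, so it is uncountable. If $\Gamma$ were finite, each point of $\Sigma_y$ would be forward asymptotic to a point of $\Gamma$. Then for some $k$ and some $q\in\Gamma$, uncountably many $w\in\Sigma_y$ would satisfy $f^k(w)\in W^s(q)\cap B(q,e/4)$. Two of them, $w\neq w'$, would be so close that $f^k(w')\in W^u(f^k(w))$. This is impossible, since these two points are also in the same stable class.

By Claim 3, $\Int\Gamma\ne\emptyset$. The boundary $\partial\Gamma$ is compact, invariant and disjoint from $\Int\Gamma$. So it is finite, again by Claim 3. A finite set does not disconnect $M$, and Claim 4 follows.

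\vskip 0.2cm
Thus the sets $\Pi_i$ cover $M$, and the union of their interiors is dense. Fix $i$. By Claim 1 and compactness, for all $y,y'\in\Pi_i$ the set $W^s(y)\cap W^u(y')\cap\overline B(y,r)$ consists of one point $[y,y']$, which depends continuously on $(y,y')$. For $x\in\Int\Pi_i$, the maps
$$y\mapsto([y,x],[x,y]),\qquad(a,b)\mapsto[a,b]$$
are mutually inverse homeomorphisms between a neighborhood of $x$ in $M$ and a neighborhood of $(x,x)$ in $W^u(x)\times W^s(x)$.

The factors of a manifold are generalized manifolds of complementary dimensions, and metrizable generalized manifolds of dimension at most two are manifolds \cite[Section V.16]{Br}. By Fact 1 neither factor has dimension zero. So near $x$ one of the sets $W^u(x)$, $W^s(x)$ is a surface and the other is an arc.

Next we show that periodic points are dense in $\Int\Pi_i$. Let $x\in\Int\Pi_i$ satisfy $x\in\omega(x)$. Let $J\subset\Int\Pi_i$ be an arbitrarily small closed disc that is a neighborhood of $x$ in $W^u(x)$. If $k$ is large and $f^k(x)$ is close to $x$, the continuous map
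$$a\mapsto f^{-k}([a,f^k(x)])$$
sends $J$ into $W^u(x)\cap\overline B(x,\lambda^{-k}e)\subset J$. By Brouwer's theorem it has a fixed point $a$. Then $f^k(a)=[a,f^k(x)]\in W^s(a)$, so
$$d(f^{(j+1)k}(a),f^{jk}(a))\le\lambda^{-jk}d(f^k(a),a)\quad\text{ for } j\ge0 .$$
Hence $f^{jk}(a)$ converges to a periodic point $q$ with $d(q,a)\le d(f^k(a),a)/(1-\lambda^{-1})$. This bound tends to $0$ as $f^k(x)\to x$, since $[a,x]=a$. So periodic points accumulate on $x$, and such points $x$ are dense in $\Int\Pi_i$.

Finally, let $q\in\Int\Pi_i$ have period $k$, and put $g=f^{2k}$. Near $q$ we have $g([a,b])=[g(a),g(b)]$. So in the product coordinates $g$ is the product of its restrictions to $W^u(q)$ and $W^s(q)$. The germs at $q$ of $g|_{W^s(q)}$ and $g^{-1}|_{W^u(q)}$ are orientation preserving local homeomorphisms of a line or a plane, and each attracts a neighborhood uniformly to $q$. Such a germ is conjugate to $\xi\mapsto\xi/2$. This is elementary for the line, and is Ker\'ekj\'art\'o's theorem \cite{Ke} for the plane. Thus $q$ is topologically hyperbolic.

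We have shown that topologically hyperbolic periodic points are dense in $M$. Theorem B now follows from Proposition \ref{vieitez}. \qed

\end{document}
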